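\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\fg{\mathfrak g}
\def\fk{\mathfrak k}
\def\fp{\mathfrak p}
\def\fh{\mathfrak h}
\def\ft{\mathfrak t}
\def\fa{\mathfrak a}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\ch{\operatorname{ch}}
\def\Ind{\operatorname{Ind}}
\def\Ric{\operatorname{Ric}}
\def\Spin{\operatorname{Spin}}
\def\rk{\operatorname{rank}}
\def\ep{\epsilon}

\begin{document}

\title[Extremality of compact symmetric spaces]{Dirac operators and scalar curvature extremality\\ of compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
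We prove that every compact symmetric space is area-extremal for scalar curvature, and that those of compact type and dimension at least three are area-rigid. This answers Gromov's question on the bi-invariant metrics of compact Lie groups, and removes the rank restriction from the theorem of Goette and Semmelmann. As an application, all compact normal homogeneous spaces are extremal. These results come from a sharp comparison theorem for complete manifolds, and for foliations with invariant transverse measures. Its proof applies the relative index theorem to a cube of connections built from fundamental representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we settle Gromov's extremality problem for compact symmetric spaces. Write $\kappa$ for scalar curvature. A metric $g_0$ on a closed manifold is \emph{extremal} if every metric $g$ with $g\geq g_0$ and $\kappa_g\geq\kappa_{g_0}$ has $\kappa_g=\kappa_{g_0}$. It is \emph{rigid} if every such $g$ equals $g_0$. Requiring $g\geq g_0$ only on $2$-vectors gives the stronger properties of being \emph{area-extremal} and \emph{area-rigid}. Gromov asked which symmetric spaces have these properties, and in particular whether the bi-invariant metrics of compact Lie groups are extremal, \cite{Gr96,Gr18}.

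Llarull, \cite{Ll98}, treated the spheres, and Min-Oo, \cite{MO98}, the Hermitian symmetric spaces. Goette and Semmelmann, \cite{GS02}, proved area-extremality for manifolds with non-negative curvature operator and non-zero Euler characteristic. For a symmetric space $G/K$ the second condition says that
$$
d\;=\;\rk G-\rk K
$$
is zero. They also obtained results for $d=1$; see Listing, \cite{Li10}, for refinements. Goette, \cite{Go11}, proved extremality for normal homogeneous spaces of equal rank. Sun and Dai, \cite{SD20}, answered the question for Lie groups when $g$ is left invariant. To our knowledge, no irreducible space with $d\geq2$ was known to be extremal. The smallest such space is $SU(3)$.

\medskip

Our first main result has no hypothesis on the rank.

\medskip
\noindent{\bf Theorem \ref{symm}} {\em Every closed locally symmetric space of non-negative sectional curvature is area-extremal. If its fundamental group is finite and its dimension is at least $3$, it is area-rigid.}
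\medskip

The case of Lie groups leads to our second main result.

\medskip
\noindent{\bf Theorem \ref{normal}} {\em Every compact normal homogeneous space is extremal. If its fundamental group is finite, it is rigid.}
\medskip

Both hold more generally for spin maps of non-zero degree. They are deduced from a comparison theorem for maps into a \emph{model space}. By this we mean a product of a simply connected compact symmetric space, a Euclidean space, and a closed oriented manifold with non-negative curvature operator and non-zero Euler characteristic. The domain is a complete manifold $N$ with a foliation $F$ of bounded geometry and an invariant transverse measure $\Lambda$. We write $\kappa_f$ for the trace along $F$ of the pull-back by $f$ of the curvature tensor. Admissible maps, which are proper or constant at infinity, are defined in Section \ref{comparison}.

\medskip
\noindent{\bf Theorem \ref{main}} {\em Let $X$ be a model space with $\dim X=\dim F$, and let $f:N\to X$ be admissible with $\deg_\Lambda f\neq0$. Then}
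$$
\inf_N\Big(\kappa_F-\sqrt{(\kappa_X\circ f)\,\kappa_f}\,\Big)\;\leq\;0.
$$

For foliations we use the relative index theorem of Benameur and Heitsch, \cite{BH21}, which builds on that of Gromov and Lawson, \cite{GL83}. Two leafwise Dirac operators which agree near infinity, and whose Bochner terms are uniformly positive there, have a relative index given by a local integral. If this integral is not zero, the positivity must fail somewhere. In Section 6 of \cite{BH21} this is applied on a cylinder to a path of metrics, and it is remarked that one may also join two flat connections. We use $d$ paths between flat connections at the same time. One path produces only primitive cohomology classes, and it takes a product of $d$ of these to reach the fundamental class of $G/K$.

Several ingredients are taken from elsewhere. A path between gauge equivalent flat connections is the device of Vafa and Witten, \cite{VW84}. It was applied to odd dimensional spheres by Li, Su and Wang, \cite{LSW24}, and by B\"ar, \cite{Ba24}, and we claim no novelty for products of spheres. The $K$-theory classes of our paths are the generators of Hodgkin, \cite{Ho67}, and Minami, \cite{Mi75}. The pointwise estimate is essentially that of \cite{GS02}. The new step is Proposition \ref{reps}. There we factor Steinberg's Jacobian of the fundamental characters, and obtain a twisting bundle which both detects the fundamental class and obeys the sharp curvature bound over the whole cube of parameters.

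The paper is arranged as follows. Section \ref{prelim} fixes notation, and Section \ref{overview} recalls the index theorem we need. In Section \ref{bundles} we construct the twisting bundles and compute their Chern character. Section \ref{comparison} proves the comparison theorem and its corollaries. Section \ref{homog} deals with homogeneous spaces and gives examples. Three classical facts about weights are proved in the Appendix.

Note that we do not treat non-symmetric metrics with non-negative curvature operator on odd dimensional spheres, nor area-extremality of general normal homogeneous spaces.

\section{Preliminaries}\label{prelim}

All manifolds and maps are smooth. Let $F$ be an $n$ dimensional foliation of a Riemannian manifold $N$, with leafwise scalar curvature $\kappa_F$. We allow $F$ to have $N$ as its only leaf. Let $X$ be an $n$ dimensional manifold of non-negative sectional curvature, and $f:N\to X$ a map. For an orthonormal basis $e_i$ of $T_xF$, set
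$$
\kappa_f(x)=\sum_{i,j}\langle R^X(f_*e_i,f_*e_j)f_*e_j,f_*e_i\rangle,
\qquad
u_f=\kappa_F-\sqrt{(\kappa_X\circ f)\,\kappa_f}.
$$
We may arrange that $f_*e_i=\mu_i\xi_i$, with the $\xi_i$ orthonormal and $\mu_1\geq\dots\geq\mu_n\geq0$. If $K_{ij}$ is the sectional curvature of $\xi_i\wedge\xi_j$, then
\begin{equation}\label{svd}
\kappa_f=\sum_{i\neq j}\mu_i^2\mu_j^2K_{ij},\qquad \kappa_X\circ f=\sum_{i\neq j}K_{ij}.
\end{equation}
The map is \emph{area non-increasing} if $\mu_i\mu_j\leq1$ for $i\neq j$. In that case $\kappa_f\leq\kappa_X\circ f$.

For a real $2$-form $\omega$, put $|\omega|^2=\sum_{i<j}\omega_{ij}^2$, and let $c(\omega)=\sum_{i<j}\omega_{ij}e_ie_j$ be its Clifford action. Since $c(\omega)^2=-|\omega|^2+c(\omega\wedge\omega)$,
\begin{equation}\label{cliff}
\sum_a\omega_a\wedge\omega_a=0\quad\text{implies}\quad-\sum_ac(\omega_a)^2=\sum_a|\omega_a|^2.
\end{equation}

\begin{definition}
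A model space is an oriented Riemannian product $X=X_0\times X_1\times\R^k$ of dimension $n>0$. Here $X_0$ is a simply connected compact symmetric space, and $X_1$ is a closed connected oriented manifold with non-negative curvature operator and non-zero Euler characteristic. Any of the factors may be a point.
\end{definition}

For the following facts see \cite{He78}. Write $X_0=G/K$, where $G$ is compact and simply connected, and $K$ is the fixed group of an involution $\sigma$. The group $K$ is connected. Let $o$ be the base point and $\fg=\fk\oplus\fp$ the eigenspace decomposition. The metric comes from an inner product on $\fg$ which is invariant under $G$ and $\sigma$.

Fix an orthonormal basis $\zeta_a$ of $\fk$, and define $2$-forms on $\fp$ by $\omega_a(\xi,\eta)=\langle\zeta_a,[\xi,\eta]\rangle$. The canonical connection associated to a representation $\pi$ of $\fk$ has curvature
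\begin{equation}\label{can}
R(\xi,\eta)=-\pi([\xi,\eta])=-\sum_a\omega_a(\xi,\eta)\pi(\zeta_a).
\end{equation}
In particular $\langle R^{X_0}(\xi,\eta)\eta,\xi\rangle=|[\xi,\eta]|^2$, so $X_0$ has scalar curvature $\kappa_0=2\sum|\omega_a|^2$. The Jacobi identity gives $\sum\omega_a\wedge\omega_a=0$. The \emph{Casimir operator} of $\pi$ is $-\sum\pi(\zeta_a)^2$.

Let $T$ be a maximal torus of $K$. Its centralizer $H$ in $G$ is a maximal torus of $G$, and $\fh=\ft\oplus\fa$, where $\fa$ is the subspace of $\fp$ fixed by $T$. Set $r=\dim\fh$ and $d=\dim\fa$. Weights are real linear forms, and characters are viewed as functions on the Lie algebra, with $e^\lambda(\xi)=e^{i\lambda(\xi)}$.

Choose $\xi_0\in\ft$ on which no root of $G$ vanishes, and call a weight positive if it is positive on $\xi_0$. Let $\Delta$ and $\Delta_K$ be the sets of positive roots of $G$ and $K$. Let $\Delta_\fp$ be the list of positive weights of $T$ on $\fp\otimes\C$, with multiplicities. Denote their half sums by $\rho$, $\rho_K$, $\rho_\fp$, and the corresponding products $\prod(e^{\alpha/2}-e^{-\alpha/2})$ by $\delta$, $\delta_K$, $\delta_\fp$. The restrictions to $\ft$ of the elements of $\Delta$ make up $\Delta_K\sqcup\Delta_\fp$. Hence
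\begin{equation}\label{restrict}
\rho|_\ft=\rho_K+\rho_\fp,\qquad\delta|_\ft=\delta_K\delta_\fp,\qquad\dim X_0=d+2|\Delta|-2|\Delta_K|.
\end{equation}

Since $\sigma$ fixes $\xi_0$, it preserves $\Delta$. So $\rho$ vanishes on $\fa$, and $\sigma$ permutes the fundamental weights $\varpi_1,\dots,\varpi_r$. These form a basis of $\fh^*$, so the permutation has exactly $d$ transpositions. We number them so that $\sigma\varpi_i=\varpi_{d+i}$ for $i\leq d$. Let $(\pi_j,V_j)$ be the unitary representation of $G$ with highest weight $\varpi_j$, and $\chi_j$ its character.

The next lemma is proved in the Appendix. Part (2) is due to Steinberg, \cite{St65}, and part (3) goes back to Parthasarathy, \cite{P72}.

\begin{lemma}\label{classical}\
\begin{enumerate}
\item If $S\subset\{1,\dots,r\}$, every weight $\lambda$ of $\bigotimes_{j\in S}V_j$ satisfies $|\lambda|\leq|\rho|$.
\item The Jacobian determinant of $\chi_1,\dots,\chi_r$ on $\fh$ is a non-zero constant multiple of $\delta$.
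\item $|\rho|^2-|\rho_K|^2=\kappa_0/8$.
\end{enumerate}
\end{lemma}

Finally, let $\widetilde K\to K$ be the double cover induced from $\Spin(\fp)\to SO(\fp)$. A representation of $\widetilde K$ is \emph{genuine} if the non-trivial element of the kernel acts by $-1$. The highest weights of the genuine irreducible representations are the dominant forms which differ from $\rho_\fp$ by a weight of $T$.

\section{Overview of the relative index theorem}\label{overview}

Let $N$ be complete, and let $F$ be an oriented foliation, of even dimension in this section. As in \cite{BH21}, we assume that $N$, the leaves and all bundles have bounded geometry, and that $\Lambda$ is an invariant transverse measure which is finite on compact transversals. A compactly supported leafwise form $\beta$ of top degree has an integral $\int_N\beta\,d\Lambda$. This integral vanishes on the differentials of compactly supported forms.

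We consider Clifford bundles which are locally of the form $E=\cS\otimes\cE$. Here $\cS$ is the graded spinor bundle of $TF$, and $\cE$ is a Hermitian bundle with connection. The two factors need only be defined up to a common sign. The curvature $R^\cE$ and the Chern character form $\ch\cE$ are then still globally defined. The leafwise Dirac operator satisfies the Bochner identity, \cite{LM89},
\begin{equation}\label{bochner}
(D^E)^2=\nabla^*\nabla+\cR^E,\qquad\cR^E=\frac{\kappa_F}{4}+\sum_{i<j}e_ie_j\otimes R^\cE(e_i,e_j).
\end{equation}
Its measured index $\Ind_\Lambda(D^E)$ is the graded $\Lambda$-dimension of its leafwise $L^2$ kernel.

\begin{theorem}[\cite{BH21}, Theorems 5.2 to 5.4]\label{relind}
Suppose that $E$ and $E'$ are isomorphic, as graded Clifford bundles with connection, outside a compact set, and that $\cR^E$ is uniformly positive outside a compact set. Then both measured indices are finite, and
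$$
\Ind_\Lambda(D^E)-\Ind_\Lambda(D^{E'})=\int_N\widehat A(TF)\,(\ch\cE-\ch\cE')\,d\Lambda.
$$
\end{theorem}

If $\cR^E$ and $\cR^{E'}$ are uniformly positive on all of $N$, both kernels vanish by \eqref{bochner}, and so the integral is zero. This is the form in which we use the theorem.

For compact $N$, Theorem \ref{relind} follows from Connes' index theorem, \cite{C79}. When $N$ is the only leaf, it is the relative index theorem of \cite{GL83}, Section 4. The latter case suffices for Theorems \ref{closed}, \ref{symm} and \ref{normal}.

\section{The twisting bundles and their Chern character}\label{bundles}

We begin with the representation theory. Choose a basis $\eta_1,\dots,\eta_d$ of $\fa$, and a basis $\eta_{d+1},\dots,\eta_r$ of $\ft$ on which the weights of $T$ take integer values. Define functions on $\ft$ by
$$
J=\det(\partial_{\eta_a}\chi_j)_{a,j\leq d}\,\big|_\ft,\qquad
J'=\det(\partial_{\eta_a}\chi_j)_{a,j>d}\,\big|_\ft.
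$$
An empty determinant is $1$.

\begin{proposition}\label{reps}
There are genuine unitary representations $W$ and $W'$ of $\widetilde K$, one of which may be zero, with the following properties.
\begin{enumerate}
\item The difference $\chi$ of their characters satisfies $\chi\delta_K=C_1J'$ and $\chi J=C_2\delta_\fp$, for non-zero constants $C_1$ and $C_2$.
\item For every $I\subset\{1,\dots,d\}$, the Casimir operator of $\fk$ on $(W\oplus W')\otimes\bigotimes_{i\in I}V_i$ is at most $\kappa_0/8$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the Jacobian matrix of $\chi_1,\dots,\chi_r$, replace $\chi_i$ by $\chi_i-\chi_{d+i}=\chi_i-\chi_i\circ\sigma$ for $i\leq d$. The determinant is unchanged. The new functions vanish on $\ft$, and at points of $\ft$ their derivatives along $\fa$ are twice those of $\chi_i$. So on $\ft$ the matrix is block triangular, with determinant $2^dJJ'$. By Lemma \ref{classical}(2) and \eqref{restrict},
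\begin{equation}\label{factor}
JJ'=C\,\delta_K\delta_\fp,\qquad C\neq0.
\end{equation}

The functions $\chi_j|_\ft$ are invariant under the Weyl group $\mathcal W_K$ of $K$, so $J'$ is alternating under $\mathcal W_K$. Up to a power of $\sqrt{-1}$, it is an integer combination of exponentials $e^\nu$, where each $\nu$ is the restriction to $\ft$ of a weight of $\bigotimes_{j>d}V_j$. Therefore
$$
C_1J'=\sum_\nu a_\nu\sum_{w\in\mathcal W_K}\det(w)\,e^{w\nu},\qquad a_\nu\in\Z,
$$
where the sum is over those $\nu$ of this kind which are strictly dominant for $K$.

For each such $\nu$, the form $\nu-\rho_K=\rho_\fp+(\nu-\rho|_\ft)$ is dominant. As $G$ is simply connected, $\nu-\rho|_\ft$ is a weight of $T$. Thus $\nu-\rho_K$ is the highest weight of a genuine irreducible representation $W_\nu$. Let $W$ contain $a_\nu$ copies of $W_\nu$ for each positive $a_\nu$, and let $W'$ contain $-a_\nu$ copies for each negative $a_\nu$. Weyl's character formula gives $\chi\delta_K=C_1J'$, and \eqref{factor} gives the rest of (1).

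An irreducible summand of $W_\nu\otimes\bigotimes_{i\in I}V_i$ has highest weight $\nu-\rho_K+\lambda|_\ft$, for some weight $\lambda$ of $\bigotimes_{i\in I}V_i$. The Casimir operator acts on it by
$$
\big|\nu+\lambda|_\ft\big|^2-|\rho_K|^2.
$$
Now $I$ is disjoint from $\{d+1,\dots,r\}$. So $\nu+\lambda|_\ft$ is the restriction of a weight of a tensor product of \emph{distinct} fundamental representations. Restriction does not increase norms, and (2) follows from parts (1) and (3) of Lemma \ref{classical}.
\end{proof}

We use the same letters $W$ and $W'$ for the associated bundles on $X_0$, with their canonical connections. Like the spinor bundle of $X_0$, they are defined up to sign.

\medskip

Next we construct the paths of connections. Fix $i\leq d$. A section of $G\times_KV_i$ is a map $\phi:G\to V_i$ with $\phi(gh)=\pi_i(h)^{-1}\phi(g)$ for $h\in K$. For $s\in[-1,1]$, the formula
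$$
\nabla^s_\xi\phi=\xi\phi+s\,\pi_i(\xi)\phi,\qquad\xi\in\fp,
$$
defines a $G$-invariant Hermitian connection. Here $\xi$ acts as a left invariant vector field. The connection $\nabla^0$ is the canonical one, and the $1$-form $\xi\mapsto\pi_i(\xi)$ is parallel for it. So by \eqref{can}, the curvature of $\nabla^s$ is
\begin{equation}\label{curv}
R^s(\xi,\eta)=-\pi_i([\xi,\eta])+s^2[\pi_i(\xi),\pi_i(\eta)]=(1-s^2)R^0(\xi,\eta).
\end{equation}
For $v\in V_i$, the section $\pi_i(g)^{-1}v$ is parallel for $\nabla^1$, and the section $\pi_i(\sigma g)^{-1}v$ is parallel for $\nabla^{-1}$. Thus both end points are trivial connections.

Choose a function $s:[0,1]\to[-1,1]$ which is $-1$ near $0$ and $1$ near $1$. Pull the bundle back to $X_0\times[0,1]$, and give it the connection $\nabla^{s(t)}+dt\,\partial_t$. Identify the two ends by means of the two trivializations. The result is a Hermitian bundle with connection $\cV_i$ over $X_0\times\T$, where $\T=\R/\Z$. Its clutching function is $\pi_i\circ\gamma$, where
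$$
\gamma:X_0\to G,\qquad\gamma(gK)=g\,\sigma(g)^{-1}.
$$
Since $\gamma(o)$ is the identity, $\cV_i$ is trivial with its connection over $\{o\}\times\T$. Denote by $\cV_i'$ the trivial bundle of the same rank, with the trivial connection.

For the other factors of $X$ we make the usual choices. Let $\cS_1^\pm$ be the half spinor bundles of $X_1$, defined up to sign. If $k>0$, choose a map $b:\R^k\times\T^k\to S^{2k}$ of degree one which is constant outside a compact set. For $0<\ep\leq1$, let $B$ be the pull-back, by $(y,t)\mapsto b(\ep y,t)$, of a half spinor bundle of the round sphere. Let $B'$ be the trivial bundle of the same rank.

We multiply pairs of bundles as formal differences, that is
$$
(A,A')\otimes(B,B')=\big((A\otimes B)\oplus(A'\otimes B'),\ (A\otimes B')\oplus(A'\otimes B)\big).
$$
Set $\ell=d+k$, and define on $X\times\T^\ell$
\begin{equation}\label{pair}
(\cE,\cE')=(W,W')\otimes\bigotimes_{i=1}^d(\cV_i,\cV_i')\otimes(\cS_1^+,\cS_1^-)\otimes(B,B').
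\end{equation}
The bundle $\cV_i$ uses the $i$-th circle and $B$ uses the last $k$ circles. Pairs belonging to a factor of $X$ which is a point are omitted.

\begin{theorem}\label{chern}
The differential form
$$
\Theta=\int_{\T^\ell}(\ch\cE-\ch\cE')
$$
on $X$ has compact support, is homogeneous of degree $n$, and has non-zero integral.
\end{theorem}

\begin{proof}
Up to sign, $\Theta$ is a product of forms on the three factors of $X$. The form on $X_1$ is its Euler form. The form on $\R^k$ is a compactly supported $k$-form with non-zero integral, because the Chern character form of a half spinor bundle of $S^{2k}$ is its rank plus a non-zero multiple of the volume form. The form on $X_0$ is
$$
\Theta_0=(\ch W-\ch W')\wedge\int_\T\ch\cV_1\wedge\dots\wedge\int_\T\ch\cV_d.
$$
It is $G$-invariant, hence harmonic. So it suffices to prove the two remaining assertions for its cohomology class. This is done in the next two lemmas.
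\end{proof}

\begin{lemma}
The class of $\Theta_0$ has no component of degree less than $\dim X_0$.
\end{lemma}

\begin{proof}
We use the classical description of $H^*(G;\R)$, \cite{GHV}. The invariant polynomials on $\fg$ are freely generated by homogeneous $q_1,\dots,q_r$, whose degrees $m_j$ satisfy $\sum(m_j-1)=|\Delta|$. At a regular point of $\fh$, their differentials form a basis of $\fh^*$. Transgression takes them to a basis $x_1,\dots,x_r$ of the primitive classes of $G$, with $\deg x_j=2m_j-1$, and it commutes with automorphisms of $G$.

Choose each $q_j$ even or odd under $\sigma$. Since $\xi_0$ is regular and fixed by $\sigma$, the differentials at $\xi_0$ show that exactly $d$ of the $q_j$ are odd. Let these be $q_1,\dots,q_d$. They vanish on $\ft$.

The class of $\int_\T\ch\cV_i$ is $\pm\gamma^*y_i$, where $y_i$ is the pull-back by $\pi_i$ of the odd Chern character of the unitary group. As $\pi_i$ is a homomorphism, $y_i$ is primitive. We have $\sigma\circ\gamma=\iota\circ\gamma$, where $\iota$ is inversion in $G$, and $\iota^*=-1$ on primitive classes. So $\gamma^*x_j=0$ for $j>d$. It follows that $\gamma^*(y_1\cdots y_d)$ is a multiple of $\gamma^*(x_1\cdots x_d)$, which has degree $\sum_{j\leq d}(2m_j-1)$.

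On $\ft$, the Taylor series of each $\chi_j$ is a power series in $q_{d+1},\dots,q_r$. By the chain rule, $J'$ vanishes at $0$ to order at least $\sum_{j>d}(m_j-1)$. The function $\delta_K$ vanishes to order exactly $|\Delta_K|$. By Proposition \ref{reps}(1), $\chi$ vanishes to order at least
$$
m=\sum_{j>d}(m_j-1)-|\Delta_K|
$$
on $\ft$, and so, by invariance, on $\fk$. The form $\ch W-\ch W'$ is obtained by substituting a multiple of the curvature into the Taylor series of $\chi$. Hence it has no component of degree less than $2m$. Finally, \eqref{restrict} gives
$$
2m+\sum_{j\leq d}(2m_j-1)=2|\Delta|-2|\Delta_K|+d=\dim X_0.
$$
\end{proof}

\begin{lemma}
$\int_{X_0}\Theta_0\neq0$.
\end{lemma}

\begin{proof}
Let $T$ act on $X_0\times\T^d$ by left translation on $X_0$. Since $\gamma(hx)=h\gamma(x)h^{-1}$ for $h\in T$, the bundles $\cV_i$ are $T$-equivariant. The class $\ch W-\ch W'$ is a characteristic class of the equivariant principal bundle $G\to X_0$, so it also has an equivariant extension. Up to sign, $\int\Theta_0$ is the value at $\xi=0$ of
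$$
Z(\xi)=\int_{X_0\times\T^d}(\ch W-\ch W')(\xi)\,\prod_{i=1}^d\ch\cV_i(\xi),\qquad\xi\in\ft.
$$
By the localization formula, \cite{AB84}, $Z(\xi)$ is a sum over the components of the fixed set. Each term is the integral of the same class, divided by the equivariant Euler class of the normal bundle. We normalize so that a line bundle $L$ of weight $\lambda$ over a fixed component has Chern character $e^\lambda(\xi)e^{c_1(L)}$.

The component of $X_0^T$ through $o$ is the torus $Y=H/T$, with tangent space $\fa$. Over $Y$, the bundle $G\to X_0$ reduces to $H\to H/T$, which is equivariantly trivial. So on $Y$ the class $(\ch W-\ch W')(\xi)$ is the scalar $\chi(\xi)$. The Euler class of the normal bundle is a non-zero constant times $\prod_{\beta\in\Delta_\fp}\beta(\xi)$.

For $\eta\in\fa$ we have $\gamma(\exp\eta\cdot o)=\exp2\eta$. Hence, over $Y\times\T$, the bundle $\cV_i$ is a sum of line bundles indexed by the weights $\lambda$ of $V_i$, counted with multiplicity. The line bundle indexed by $\lambda$ has $T$-weight $\lambda|_\ft$. Its first Chern class is a fixed non-zero multiple of $\lambda|_\fa\wedge dt$, where $\lambda|_\fa$ is viewed as an invariant $1$-form on $Y$. Therefore, with non-zero constants $C$ and $C'$,
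$$
\int_{Y\times\T^d}\prod_i\ch\cV_i(\xi)
=C\sum_{\lambda_1,\dots,\lambda_d}\det\big(\lambda_i(\eta_a)\big)_{a,i\leq d}\;e^{\lambda_1+\dots+\lambda_d}(\xi)=C'J(\xi),
$$
where $\lambda_i$ runs over the weights of $V_i$. By Proposition \ref{reps}(1), the contribution of $Y\times\T^d$ to $Z(\xi)$ is
$$
\Phi(\xi)=C''\prod_{\beta\in\Delta_\fp}\frac{\sin(\beta(\xi)/2)}{\beta(\xi)/2},\qquad C''\neq0.
$$

It remains to see that the other components do not cancel this one. If $gK$ is fixed by $T$, then $g^{-1}Tg$ is a maximal torus of $K$. So we may choose the representative $g$ to normalize $T$, and the component through $gK$ is then $gY$. For $y\in Y$,
$$
\gamma(gy)=g\gamma(y)g^{-1}\cdot\gamma(gK).
$$
The element $\gamma(gK)$ commutes with $T$, so it lies in the connected group $H$. A path from it to the identity in $H$ gives an equivariant homotopy of clutching functions, which removes the last factor.

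Thus translation by $g$ identifies the bundles $\cV_i$ over $gY\times\T$ with those over $Y\times\T$, the action of $T$ being composed with conjugation by $g^{-1}$. It does the same for the homogeneous bundles, and it preserves the orientation of $X_0$. So $gY\times\T^d$ contributes $\Phi(\operatorname{Ad}_g^{-1}\xi)$. Letting $\xi\to0$, we find that $Z(0)$ is $C''$ times the number of components of $X_0^T$.
\end{proof}

\section{The comparison theorem and area-extremality}\label{comparison}

Let $X$ be a model space of dimension $n$. Let $(N,F,\Lambda)$ be as in Section \ref{overview}, except that $F$ now has dimension $n$, of either parity. A map $f:N\to X$ is a \emph{spin map} if $w_2(TF)=f^*w_2(TX)$. A spin map is \emph{admissible} if each of its derivatives is bounded, and one of the following holds:
\begin{itemize}
\item $f$ is proper;
\item $X$ is compact and $f$ is constant outside a compact set.
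\end{itemize}
In both cases Stokes' theorem gives a real number $\deg_\Lambda f$ such that
$$
\int_Nf^*\beta\,d\Lambda=\deg_\Lambda f\,\int_X\beta
$$
for all compactly supported $n$-forms $\beta$ on $X$. When $N$ is the only leaf and $\Lambda$ is counting measure, this is the usual degree.

\begin{theorem}\label{main}
If $f:N\to X$ is admissible and $\deg_\Lambda f\neq0$, then $\inf_Nu_f\leq0$.
\end{theorem}

The identity map of $X$ shows that this is sharp. We state two corollaries before giving the proofs.

\begin{theorem}\label{closed}
Let $f:N\to M$ be a spin map of non-zero degree between closed connected oriented Riemannian $n$-manifolds. Suppose that some Riemannian covering of $M$ is a model space.
\begin{enumerate}
\item If $\kappa_N\geq\sqrt{(\kappa_M\circ f)\,\kappa_f}$ everywhere, then equality holds everywhere.
\item If $f$ is area non-increasing and $\kappa_N\geq\kappa_M\circ f$, then $\kappa_N=\kappa_M\circ f=\kappa_f$.
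\item If in (2) we also have $0<2\Ric_M<\kappa_M$, then $f$ is a Riemannian covering.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{symm}
Every closed locally symmetric space of non-negative sectional curvature is area-extremal. If its fundamental group is finite and its dimension is at least $3$, it is area-rigid.
\end{theorem}

The proof of Theorem \ref{main} uses the following version of the estimate in \cite{GS02}.

\begin{lemma}\label{CS}
Let $\theta_a$ be real $2$-forms with $\sum\theta_a\wedge\theta_a=0$. Let $A_a$ be skew Hermitian operators with $-\sum A_a^2\leq\tau$. Then the self-adjoint operator $\sum c(\theta_a)\otimes A_a$ has norm at most $\big(\tau\sum|\theta_a|^2\big)^{1/2}$.
\end{lemma}

\begin{proof}
The operators $c(\theta_a)$ are skew Hermitian. By the Cauchy--Schwarz inequality and \eqref{cliff},
$$
\Big|\sum_a\langle(c(\theta_a)\otimes A_a)\psi,\psi\rangle\Big|^2
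\leq\sum_a|c(\theta_a)\psi|^2\,\sum_a|A_a\psi|^2
\leq\tau\sum_a|\theta_a|^2\,|\psi|^4.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Give $\widehat N=N\times\T^\ell$ the product metric, with $\ep^{-2}\sum dt_i^2$ on the torus. The foliation $\widehat F=F\times\T^\ell$ has scalar curvature $\kappa_F$ and invariant transverse measure $\Lambda$. Its dimension $p=n+\ell$ is even, by \eqref{restrict} and because $\dim X_1$ is even. Put $\widehat f=f\times\mathrm{id}$, and
$$
E=\cS\otimes\widehat f^*\cE,\qquad E'=\cS\otimes\widehat f^*\cE',
$$
where $\cS$ is the local spinor bundle of $T\widehat F$.

These Clifford bundles exist globally. Indeed, $T\widehat F\oplus\widehat f^*TX$ is spin. A spin structure on it lifts the structure group $SO(p)\times K\times SO(\dim X_1)$ to
$$
\big(\Spin(p)\times\widetilde K\times\Spin(\dim X_1)\big)\big/\{(z_1,z_2,z_3)\in\{\pm1\}^3:z_1z_2z_3=1\},
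$$
and this group acts on the fibers of $E$ and $E'$ because $W$ and $W'$ are genuine. Both bundles have bounded geometry, since the derivatives of $f$ are bounded.

They are also isomorphic, with their connections, outside a compact set. If $f$ is proper and $k=0$, then $N$ is compact. If $f$ is proper and $k>0$, the claim follows from \eqref{pair}, since $B$ and $B'$ are isomorphic outside a compact set. If $f$ is constant at infinity, we choose $o$ to be the $X_0$ component of its value there. Near infinity, $\widehat f^*\cE$ and $\widehat f^*\cE'$ are then trivial with trivial connections. Their ranks agree by \eqref{pair} if $d>0$, and by Theorem \ref{chern} if $d=0$.

We claim that, for a constant $C$ independent of $\ep$,
\begin{equation}\label{lower}
\cR^E\geq\tfrac14u_f-C\ep\qquad\text{and}\qquad\cR^{E'}\geq\tfrac14u_f-C\ep.
\end{equation}
The curvature of a tensor product is the sum of the curvatures of its factors. In \eqref{bochner}, the contribution of $B$ is $O(\ep^2)$, since $B$ is pulled back from the sphere by a map whose differential is $O(\ep)$. The other terms which involve a unit vector tangent to the torus are $O(\ep)$. So we need only estimate the terms in which both vectors are tangent to $F$. Write $f_0$ and $f_1$ for the components of $f$ in $X_0$ and $X_1$.

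Consider one of the tensor products whose direct sum is $\cE\oplus\cE'$, at a point of $\widehat N$. Set $v_i=1-s(t_i)^2$ if it contains the factor $\cV_i$, and $v_i=0$ if it contains $\cV_i'$. In both cases $0\leq v_i\leq1$, and we identify the fiber of that factor with $V_i$. By \eqref{can} and \eqref{curv}, the bundles coming from $X_0$ contribute
$$
-\sum_ac(f_0^*\omega_a)\otimes\Big(\pi_W(\zeta_a)+\sum_{i=1}^dv_i\,\pi_i(\zeta_a)\Big),
$$
where $\pi_W$ is the action of $\fk$ on $W$ or $W'$.

This operator depends affinely on $v\in[0,1]^d$. So its norm is at most its largest norm at a vertex of the cube. At a vertex, the expression in parentheses is the action of $\zeta_a$ on one of the representations in Proposition \ref{reps}(2), tensored with a trivial representation. Thus Lemma \ref{CS} applies with $\tau=\kappa_0/8$. Since $\sum|f_0^*\omega_a|^2=\kappa_{f_0}/2$, the norm is at most $\frac14\sqrt{\kappa_0\kappa_{f_0}}$.

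The curvature operator of $X_1$ is non-negative. So at each point it has the form $\sum\theta_a\otimes\theta_a$, and the Bianchi identity gives $\sum\theta_a\wedge\theta_a=0$. The scalar curvature of $X_1$ is $\kappa_1=2\sum|\theta_a|^2$, and its spinor bundles have curvature $-\sum\theta_a\otimes\frac12c(\theta_a)$. By \eqref{cliff}, Lemma \ref{CS} applies to the forms $f_1^*\theta_a$ with $\tau=\kappa_1/8$. The contribution of $X_1$ therefore has norm at most $\frac14\sqrt{(\kappa_1\circ f_1)\kappa_{f_1}}$.

As $\kappa_X=\kappa_0+\kappa_1$ and $\kappa_f=\kappa_{f_0}+\kappa_{f_1}$, the sum of the two bounds is at most $\frac14\sqrt{(\kappa_X\circ f)\kappa_f}$. This proves \eqref{lower}.

Now suppose that $\inf u_f>0$. For small $\ep$, both Bochner terms are uniformly positive on all of $\widehat N$. Theorems \ref{relind} and \ref{chern} then give
$$
0=\int_{\widehat N}\widehat A(T\widehat F)\,\widehat f^*(\ch\cE-\ch\cE')\,d\Lambda
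=\int_N\widehat A(TF)\,f^*\Theta\,d\Lambda
=\deg_\Lambda f\,\int_X\Theta.
$$
The last equality holds because $\Theta$ is homogeneous of degree $n$. Neither factor on the right is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
For (1), we may assume that $n\geq3$, by taking the product of $f$ with the identity of a flat $2$-torus. Suppose that the continuous function $u_f$ is non-negative and not identically zero. We make it strictly positive by a conformal change, as in \cite{KW75}.

Choose a smooth function $v$, not identically zero, with $0\leq v\leq u_f$. Put $a=4(n-1)/(n-2)$. The operator $a\nabla^*\nabla+v$ has lowest eigenvalue $\lambda>0$, with an eigenfunction $\phi>0$. Multiply the metric of $N$ by $\phi^{4/(n-2)}$. This multiplies $\sqrt{\kappa_f}$ by $\phi^{-4/(n-2)}$. So it replaces $u_f$ by
$$
\phi^{-(n+2)/(n-2)}\big(a\nabla^*\nabla\phi+u_f\phi\big)\;\geq\;\lambda\phi^{-4/(n-2)}\;>\;0.
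$$

Let $X\to M$ be the covering by a model space. The map $N\times_MX\to X$ is proper and has the same degree as $f$. Its restriction to some component has non-zero degree. That component is a Riemannian covering of $N$, so it has bounded geometry, the restricted map is admissible, and $u_f$ has a positive infimum on it. This contradicts Theorem \ref{main}.

For (2), \eqref{svd} gives $0\leq\kappa_f\leq\kappa_M\circ f$, so
$$
\kappa_N\geq\kappa_M\circ f\geq\sqrt{(\kappa_M\circ f)\kappa_f}.
$$
By (1), these are equalities, and the assertion follows.

For (3), note that the hypothesis forces $n\geq3$. By (2) and \eqref{svd}, $\mu_i\mu_j=1$ whenever $K_{ij}>0$. Since $\Ric_M>0$, there is $j<n$ with $K_{jn}>0$, and so $\mu_1\mu_n\geq\mu_j\mu_n=1$. As $\mu_1\mu_2\leq1$, we get $\mu_2=\dots=\mu_n=1/\mu_1$. If $\mu_1>1$, then $K_{ij}=0$ for all $i,j\geq2$. This gives $\kappa_M=2\Ric_M(\xi_1,\xi_1)$, which is excluded. So all $\mu_i=1$, and $f$ is a local isometry of closed manifolds.
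\end{proof}

\begin{proof}[Proof of Theorem \ref{symm}]
Passing to a double cover, we may assume that the space $(M,g_0)$ is oriented. Its universal cover is a model space $X_0\times\R^k$. The identity $(M,g)\to(M,g_0)$ is a spin map of degree one, whether or not $M$ is spin. So Theorem \ref{closed}(2) gives area-extremality.

If the fundamental group is finite, then $k=0$. Each irreducible factor of $X_0$ is Einstein, with positive scalar curvature and dimension at least $2$. Hence $0<2\Ric\leq\kappa$, and the second inequality is strict unless $X_0$ is a single $2$-sphere. Now apply Theorem \ref{closed}(3).
\end{proof}

\section{Lie groups, homogeneous spaces, and extremal metrics}\label{homog}

A compact \emph{normal homogeneous space} is a quotient $M=Q/U$ of a compact connected Lie group $Q$ by a closed subgroup, with the metric induced by a bi-invariant metric on $Q$. The group $Q$ is a symmetric space, and we show that its extremality descends to $M$.

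\begin{theorem}\label{normal}
Every compact normal homogeneous space $M$ is extremal. If its fundamental group is finite, it is rigid.

More generally, let $M$ be oriented and let $N$ be closed, connected, oriented and of the same dimension. Let $f:N\to M$ be a $1$-Lipschitz spin map of non-zero degree, with $\kappa_N\geq\kappa_M$. Then $\kappa_N=\kappa_M$. If $\pi_1(M)$ is finite, then $f$ is a Riemannian covering.
\end{theorem}

\begin{proof}
Passing to finite covers, we may assume that $U$ is connected. Then $M$ is orientable, and it suffices to prove the statement about maps.

The metric of $Q$ is the connection metric of the principal bundle $Q\to M$, for the connection whose horizontal spaces are orthogonal to the fibers. Let $\Omega$ be the curvature of this connection. Give $P=f^*Q$ the connection metric determined by the metric of $N$, the pulled back connection, and the same metric on $U$.

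The induced map $h:P\to Q$ has the same degree as $f$. It is an isometry on vertical spaces, and it takes horizontal spaces to horizontal spaces with the singular values $\mu_i\leq1$ of $f$. So $h$ is $1$-Lipschitz. The pull-back of $TM$ to $Q$ is trivial, as is the vertical tangent bundle of $P$. Since $f$ is a spin map, $w_2(TP)=0$, so $h$ is a spin map.

O'Neill's formula for submersions with totally geodesic fibers, \cite{Be87}, 9.37, applied to $P$ and to $Q$, gives
$$
\kappa_P-\kappa_Q=(\kappa_N-\kappa_M)+\frac14\sum_{i,j}(1-\mu_i^2\mu_j^2)\,|\Omega(\xi_i,\xi_j)|^2.
$$
Both terms on the right are non-negative. By Theorem \ref{closed}(2), $\kappa_P=\kappa_Q=\kappa_h$. In particular $\kappa_N=\kappa_M$.

Suppose that $\mu_n<1$ at some point. Let $\xi$ be the element of the Lie algebra $\mathfrak q$ of $Q$ obtained by left translating a horizontal lift of $\xi_n$. By \eqref{svd}, applied to $h$, the equality $\kappa_h=\kappa_Q$ forces $\Ric_Q(\xi,\xi)=0$. An orthonormal pair $\xi,\eta$ in $\mathfrak q$ has sectional curvature $\frac14|[\xi,\eta]|^2$, so $\xi$ is central. It is also orthogonal to the Lie algebra of $U$. Hence $\langle\xi,\cdot\rangle$ descends to a closed nowhere zero $1$-form on $M$. Such a form is not exact, so $\pi_1(M)$ is infinite. Thus if $\pi_1(M)$ is finite, $f$ is a local isometry.
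\end{proof}

\noindent{\bf Examples.}
The irreducible simply connected compact symmetric spaces with $d\geq2$ are the simple Lie groups of rank at least $2$, together with
$$
SU(m)/SO(m)\ \ (m\geq5),\quad SU(2m)/Sp(m)\ \ (m\geq3),\quad E_6/F_4,\quad E_6/PSp(4).
$$
All of them are area-rigid by Theorem \ref{symm}.

For a simply connected group $Q=(Q\times Q)/Q$, the construction is especially simple. The function $J'$ is a multiple of $\delta_K$, so $\chi$ is constant, and we are twisting by the tensor product of all the fundamental representations of $Q$. For $SU(3)$ this is $\C^3\otimes\overline{\C^3}$, the sum of the adjoint representation and a trivial line. The spinor module consists of two copies of the adjoint representation, so the Casimir bound is attained. The gain over twisting by the spinors is that the connections on the two tensor factors can be moved independently.

Theorem \ref{normal} shows, for instance, that the normal homogeneous metrics on the Stiefel manifolds $SO(m)/SO(j)$, $SU(m)/SU(j)$ and $Sp(m)/Sp(j)$, with $2\leq j<m$, are rigid. The same holds for the Berger spaces $SO(5)/SO(3)$ and $SU(5)/(Sp(2)\cdot S^1)$.

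\section{Appendix}

\begin{proof}[Proof of Lemma \ref{classical}]
For (1), put $\varpi=\sum_{j\in S}\varpi_j$. Applying the Weyl group, we may assume that $\lambda$ is dominant. As $\varpi-\lambda$ is a sum of positive roots,
$$
|\lambda|^2\leq\langle\lambda,\varpi\rangle\leq|\varpi|^2.
$$
Since $\rho=\sum_{j=1}^r\varpi_j$, the weight $\rho-\varpi$ is dominant. Dominant weights of a semisimple group have non-negative inner products, so $|\varpi|\leq|\rho|$.

For (2), the Jacobian is alternating under the Weyl group of $G$. So it is a linear combination of sums $\sum_w\det(w)e^{w(\rho+\lambda)}$ with $\lambda$ dominant. Its exponents are weights of $\bigotimes_{j=1}^rV_j$, so by (1) only $\lambda=0$ occurs. By Weyl's denominator formula, the Jacobian is a multiple of $\delta$. The term $e^\rho$ arises only from the highest weights. Up to a power of $\sqrt{-1}$, its coefficient is the determinant of the basis $\varpi_1,\dots,\varpi_r$, which is not zero.

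For (3), let $\fk$ act on the spinor module of $\fp$. The element $\zeta_a$ acts by $\frac12c(\omega_a)$. By \eqref{cliff}, the Casimir operator is the scalar $\frac14\sum|\omega_a|^2=\kappa_0/8$. The weights of this module are the forms $\frac12\sum_{\beta\in\Delta_\fp}\pm\beta$. Among them $\rho_\fp$ is the largest on $\xi_0$, so it is the highest weight of an irreducible summand. Hence
$$
\kappa_0/8=|\rho_\fp+\rho_K|^2-|\rho_K|^2.
$$
By \eqref{restrict}, and since $\rho$ vanishes on $\fa$, the first term on the right is $|\rho|^2$.
\end{proof}

\end{document}
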